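\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\Syn}{\mathrm{Syn}}
\DeclareMathOperator{\colim}{colim}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Torsion exponents at higher chromatic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much torsion a connective spectrum $X$ can hide from the
truncated Brown--Peterson spectrum $\BP{h}$. If $\BP{h}_*X$ has bounded
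exponent, then $\tau_{\leq n}X$ is annihilated by
$p^{n/(2p^{h+1}-2)+O(1)}$. For arbitrary connective $X$, the same bound holds
for the classes in $\pi_nX$ whose $\BP{h}$-Adams filtration exceeds a
constant. Both bounds are optimal up to a constant factor, at every prime and
height. The case $h=0$ is a theorem of Mathew. The main new input is that
complex bordism detects the exponential growth rate of torsion in the smash
powers of a map.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and let $X$ be a connective $p$-local spectrum. A homology
theory $E$ sees only part of the torsion in $\pi_nX$, and one would like to
bound the rest in terms of $n$ alone. For ordinary homology such bounds go
back to Arlettaz \cite{Arl}, and the right one was found by Mathew.

\begin{theorem}[Mathew \cite{Mat}]
\label{mathew}
The least power of $p$ which annihilates the kernel of
$\pi_nX\to H_n(X;\mathbb Z)$ for all connective $p$-local $X$ is
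$p^{n/(2p-2)+O(1)}$.
\end{theorem}

The number $2p-2$ is the degree of $v_1$, and Mathew's extremal examples are
detected by $K$-theory. This suggests that the theorem is the first of a
sequence, in which a homology theory that sees $v_1,\dots,v_h$ leaves over an
amount of torsion governed by $v_{h+1}$. The goal of this paper is to prove
that this is so. Let $\BP h$ be the truncated Brown--Peterson spectrum, with
coefficients $\Zp[v_1,\dots,v_h]$, so that $\BP 0=H\Zp$.

\begin{theorem}
\label{postnikov}
For each $h\geq0$ there is a constant $C=C(p,h)$ with the following
properties.
\begin{enumerate}[(a)]
\item If $X$ is connective and $p^c$ annihilates $\BP h_iX$ for all
$i\leq n$, then
\[ \exp_p(\tau_{\leq n}X)\leq \frac{n}{2p^{h+1}-2}+C(c+1). \]
\item For each $n\geq 0$ there is a connective $X$ such that $p$ annihilates
$\BP h_*X$, while $\exp_p(\pi_nX)>\frac{n}{2p^{h+1}-2}$.
\end{enumerate}
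\end{theorem}

For $h\geq1$, the kernel of the $\BP h$-Hurewicz map itself can have
exponent as large as in Theorem~\ref{mathew}; see Example~\ref{filtone}. The
smaller exponent appears after a bounded number of further steps in the Adams
filtration. Write $e_E(n,s)$ for the least $k$ such that $p^k$ annihilates
every class of $E$-Adams filtration $\geq s$ in $\pi_nX$, for every
connective $X$. Theorem~\ref{mathew} computes $e_{\BP0}(n,1)$.

\begin{theorem}[Main theorem]
\label{main}
For each $h\geq0$ there are constants $s_0$ and $C$, depending only on $p$
and $h$, such that for all $n\geq0$ and $s\geq s_0$,
\[
\floor{\frac{n}{2p^{h+1}-2}}+1-s\ \leq\ e_{\BP h}(n,s)\ \leq\
\frac{n}{2p^{h+1}-2}+C .
\]
\end{theorem}

The same growth rate holds for $ko$ and $ku$, with $h=1$, and for $2$-local
$\mathit{tmf}$, with $h=2$ (Corollary~\ref{others}). The proof passes through
the limiting case $h=\infty$.

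\begin{theorem}
\label{MUcase}
For each $\epsilon>0$ there are $s$ and $C$ such that
$e_{MU}(n,s)\leq\epsilon n+C$ for all $n$.
\end{theorem}

This is an instance of a general detection result, Theorem~\ref{detect}: the
smash powers of a map to $S^0$ have the same growth rate of torsion in the
sphere as in $MU$.

We compare these statements with earlier work. Mathew's upper bound comes from
the vanishing line in the classical Adams spectral sequence. Such lines alone
do not give Theorem~\ref{postnikov} for $h\geq 1$, since the Moore spectrum
satisfies its hypothesis and has classes along a line of slope $1/(2p-2)$.
For the sphere, Davis--Mahowald \cite{DM}, Gonz\'alez \cite{Gon} and
Burklund \cite[App.~B]{BHS} used $ko$- and $\BP1$-resolutions to get
improved linear bounds on torsion exponents. The last of these has slope
$\frac{2p-1}{2p-2}\cdot\frac{1}{2p^2-2}$ at odd primes. Burklund \cite{Bur}
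then proved that $\exp_p(\pi_nS^0)=o(n)$, by combining the nilpotence theorem
\cite{DHS} with a bound on the Adams--Novikov $E_2$-page of the sphere.
Theorem~\ref{MUcase} applies to all connective spectra, and it removes the
nilpotence theorem from that argument (Corollary~\ref{lines}). Finally,
answering a question from \cite{MatEx}, it is shown in \cite[App.~B]{BHS} that
$e_{\BP h}(n,s)=0$ once $s\geq n/(2p^{h+1}-2)+o(n)$. Theorem~\ref{main}
treats the opposite range, in which $s$ is fixed. The two results together
determine $e_{\BP h}(n,s)$ asymptotically in both variables
(Corollary~\ref{twovar}).

We do not determine the growth of the exponents of the stable stems
themselves, nor the optimal exponent in the nilpotence theorem, which is the
question of Hopkins recalled in \cite{Mat}. The constants $s_0$ and $C$ are not
made explicit.

The plan is as follows. We prove Theorem~\ref{MUcase} by climbing Ravenel's
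tower $X(m)$. In degree $n$, and up to torsion of order polynomial in $n$, we
recover $X(m)$ from just two copies of $X(m+1)$, joined by an analog of the de
Rham differential. Next, a flatness argument shows that the bound of
Theorem~\ref{main} holds after mapping to any finite stage $T$ of the
Adams--Novikov tower. Theorem~\ref{MUcase} provides maps from the skeleta of
$T$ back to the sphere, at the price of a power of $p$. That power is paid for
by the connectivity of the cells on which it is needed, and this leaves an
error of $O(1)$. The lower bounds come from explicit $MU$-modules.

\subsection*{Notation}
All spectra, including $S^0$ and $MU$, are $p$-local. For a spectrum or an
abelian group $X$, we write $\exp_p(X)$ for the least $k$ with
$p^k\,\mathrm{id}_X=0$, or $\infty$ if there is none. A spectrum is
$n$-connective if its homotopy vanishes below degree $n$. We extend the
Hazewinkel generators $v_1,v_2,\dots$ to polynomial generators of $MU_*$, put
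$v_0=p$, and let $\BP h$ be the quotient of $MU$ by the polynomial generators
other than $v_1,\dots,v_h$. It admits the structure of an
$\mathbb E_1$-ring \cite{Ang}.

\section{Definitions}

We give each connective spectrum $K$ of finite type a minimal cell structure,
with skeleta $K^{(n)}$, and use the product structure on smash products.

\begin{definition}
Let $E$ be a connective ring spectrum of finite type with $\pi_0E=\Zp$, and
let $\theta_E\colon I_E\to S^0$ be the fiber of the unit. A class in $\pi_nX$
has \emph{$E$-Adams filtration $\geq s$} if it lifts to
$I_E^{\wedge s}\wedge X$.
\end{definition}

\begin{definition}
Let $\theta\colon K\to S^0$ be a map with $K$ connective of finite type, and
let $Z$ be a spectrum. Let $o_n(\theta;Z)$ be the least $k$ (possibly
$\infty$) for which $p^k\theta\wedge 1\colon K^{(n)}\wedge Z\to Z$ is null. The
\emph{growth rate} of $\theta$ on $Z$ is
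\[
\gamma(\theta;Z)=\inf_{s\geq1}\ \limsup_{n\to\infty}\
\frac{o_n(\theta^{\wedge s};Z)}{n}.
\]
\end{definition}

The number $o_n(\theta^{\wedge s};Z)$ is nondecreasing in $n$ and
nonincreasing in $s$. If $Z$ is a ring spectrum, then $p^{o_n(\theta;Z)}$ is
the order of the composite $K^{(n)}\to S^0\to Z$.

\begin{lemma}
\label{universal}
We have $e_E(n,s)=o_n(\theta_E^{\wedge s};S^0)$.
\end{lemma}
\begin{proof}
Let $W=(I_E^{\wedge s})^{(n)}$. For connective $X$, the map
$\pi_n(W\wedge X)\to\pi_n(I_E^{\wedge s}\wedge X)$ is onto, which gives one
inequality. For the other, take $X=\Sigma^n\mathbb DW$, where $\mathbb D$ is
Spanier--Whitehead duality. This is connective, and the map $W\to S^0$ is a
class in $\pi_nX$ of filtration $\geq s$.
\end{proof}

Exponents may add in a cofiber sequence, but growth rates do not. This is
analogous to the genericity of vanishing lines \cite{HPSm}.

\begin{proposition}
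\label{extension}
If $Z'\to Z\to Z''$ is a cofiber sequence, then
$\gamma(\theta;Z)\leq\max(\gamma(\theta;Z'),\gamma(\theta;Z''))$.
\end{proposition}
\begin{proof}
Let $\phi\colon K\to S^0$ be a map whose restriction to $K^{(n)}$ becomes null
after smashing with $Z'$ and after smashing with $Z''$. We claim that, for
each $N\geq1$, the restriction of $\phi^{\wedge(N+1)}$ to the $Nn$-skeleton
becomes null after smashing with $Z$.

Consider the filtered spectra
\[
K_\bullet=(K\leftarrow K^{(n)}\leftarrow0\leftarrow\cdots),\qquad
Z_\bullet=(Z\leftarrow Z'\leftarrow0\leftarrow\cdots),
\]
and their Day convolution $Y_\bullet=K_\bullet\otimes Z_\bullet$. Thus
$Y_0=K\wedge Z$, the spectrum $Y_1$ is the fiber of
$K\wedge Z\to(K/K^{(n)})\wedge Z''$, and $Y_2=K^{(n)}\wedge Z'$. Choose a
factorization of $\phi\wedge Z''$ through $(K/K^{(n)})\wedge Z''$. On fibers
it gives a map $Y_1\to Z'$ covering $\phi\wedge Z$, whose restriction to
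$K\wedge Z'$ is $\phi\wedge Z'$. This map is null on $Y_2$. So
$\phi\wedge Z$ lifts to a filtered map
$K_\bullet\otimes Z_\bullet\to Z_\bullet$.

Iterating, $\phi^{\wedge(N+1)}\wedge Z$ lifts to a filtered map
$K_\bullet^{\otimes(N+1)}\otimes Z_\bullet\to Z_\bullet$. Since $Z_2=0$, it
is null on $D\wedge Z$, where $D\subset K^{\wedge(N+1)}$ consists of the
cells with at least two factors in $K^{(n)}$. Every other cell has dimension
at least $N(n+1)$, and the claim follows.

Taking $\phi=p^k\theta^{\wedge s}$, we obtain
\[
o_{Nn}(\theta^{\wedge s(N+1)};Z)\leq(N+1)
\max\bigl(o_n(\theta^{\wedge s};Z'),\,o_n(\theta^{\wedge s};Z'')\bigr).
\]
This is the desired inequality up to a factor $(N+1)/N$, and $N$ is arbitrary.
\end{proof}

\section{Complex bordism}

In this section we prove the following result.

\begin{theorem}
\label{detect}
For every map $\theta\colon K\to S^0$ with $K$ connective of finite type,
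$\gamma(\theta;S^0)=\gamma(\theta;MU)$.
\end{theorem}

Let $X(m)$ be the Thom spectrum of $\Omega SU(m)\to\Omega SU\simeq BU$. Then
$X(1)=S^0$ and $\colim X(m)=MU$. We compare $X(m)$ with $X(m+1)$ in two ways.
The first comparison uses the James--Hopf maps and the self-map $b$ of
Devinatz, Hopkins and Smith \cite{DHS}. We need only that $b$ has order $p$,
and not that it is nilpotent.

Fix $m\geq1$. Put $m_j=mp^j$ and $B_j=\Omega S^{2m_j+1}$, and let
$H\colon B_j\to B_{j+1}$ be the $p$th James--Hopf map. Its homotopy fiber is
$p$-locally the stage $J_{p-1}S^{2m_j}$ of the James construction
\cite{Toda}. We work with local systems of spectra on $B_j$ under the
pointwise smash product, whose unit is written $\one$. Since $B_j$ is simply
connected, a local system with bounded below stalk has the same lowest nonzero
homotopy group as its colimit.

Let $R_j$ be the left Kan extension of $S^0$ from the basepoint of $B_j$. Its
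stalk is $\Sigma^\infty_+\Omega B_j$. For any local system $\mathcal F$, the
stalk $\mathcal F_*$ at the basepoint is both the spectrum of maps
$R_j\to\mathcal F$ and the colimit of $R_j\wedge\mathcal F$. The evaluation
map $\Sigma^\infty B_j\to S^{2m_j}$ is a stable cohomotopy class, which we
regard as a map
\[ \partial_j\colon\one\to\Sigma^{2m_j}\one . \]
Let $D_j$ be its fiber, which has stalk $S^0\vee S^{2m_j-1}$. We suppress
pullback along $H$ from the notation.

Any smash product of the $R_j$ and $D_j$ has connective stalk, and its
natural map to $\one$ identifies $\pi_0$ of the stalk with $\Zp$. A map
between two such products therefore has a \emph{degree} in $\Zp$. Over $B_j$,
maps out of $R_j$ are classified by their degree.

\begin{lemma}
\label{onestep}
Let $u\colon R_j\to D_j\wedge R_{j+1}$ be the map of degree one over $B_j$.
There is a map $r$ in the other direction with $ru=p$.
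\end{lemma}
\begin{proof}
We may take $j=0$. On colimits, $\partial_0$ induces the cap product
$H_{2ma}(B_0)\to H_{2m(a-1)}(B_0)$, which is multiplication by $a$ on $\Zp$.
So $\colim D_0$ has homology $\Zp$ in degree $0$ and $\Zp/a$ in degree
$2ma-1$ for $a\geq1$. Hence the cofiber of the degree one map $R_0\to D_0$
has lowest homotopy group $\mathbb Z/p$, in degree $2mp-1$. In particular,
\begin{equation}
\label{kernel}
p\cdot\ker\bigl(\pi_{2mp-2}(R_0)_*\to\pi_{2mp-2}(D_0)_*\bigr)=0 .
\end{equation}

The colimit of $D_0\wedge R_1$ is the colimit of $D_0$ over the fiber of $H$.
The same calculation, restricted to $0\leq a\leq p-1$, shows that its
homology is $\Zp$ in degrees $0$ and $2mp-1$. Thus the cofiber of $u$ has
colimit $S^{2mp-1}$. A generator of the lowest homotopy group of its stalk
gives a map to it from $\Sigma^{2mp-1}R_0$. This map is an equivalence on
colimits, and so is an equivalence. We obtain a cofiber sequence
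\[
\Sigma^{2mp-2}R_0\xrightarrow{\ b\ }R_0\xrightarrow{\ u\ }D_0\wedge R_1 .
\]
The class $b$ lies in the kernel in \eqref{kernel}. So $pb=0$, and
$p\colon R_0\to R_0$ extends over $u$.
\end{proof}

Put $P_j=D_0\wedge\dots\wedge D_{j-1}$, a local system on $B_0$.

\begin{lemma}
\label{dividedpowers}
For $j\geq1$ there is a map $P_j\to P_{j+1}$ of degree $p$.
\end{lemma}
\begin{proof}
We first check that $\partial_{j-1}^p=p!\,\partial_j$. By the James
splitting, stable cohomotopy classes on $B_{j-1}$ are determined by their
pullbacks along the multiplication maps $(S^{2m_{j-1}})^a\to B_{j-1}$. The
class $\partial_{j-1}$ pulls back to $x_1+\dots+x_a$, where the projections
$x_i$ commute and square to zero. By the combinatorial definition of $H$, the
class $\partial_j$ pulls back to the $p$th elementary symmetric function of
the $x_i$. This proves the relation.

The square of $\partial_{j-1}$ acts by zero on its fiber $D_{j-1}$. Hence
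$p\partial_j$ acts by zero on $P_j$. As $P_{j+1}$ is the fiber of
$\partial_j$ on $P_j$, the map $p\colon P_j\to P_j$ lifts to $P_{j+1}$.
\end{proof}

\begin{proposition}
\label{layer}
There are a fiber sequence $Y\to X(m+1)\to\Sigma^{2m}X(m+1)$ and a map
$X(m)\to Y$ with the following property. If $W$ is a finite spectrum of
dimension $\leq n$, and $J\geq1$ satisfies $2mp^J>n+1$, then $p^{2J-1}$
annihilates the kernel of $[W,X(m)]\to[W,Y]$.
\end{proposition}
\begin{proof}
The Thom spectra of the fibers of $\Omega SU(m+1)\to B_0$ form a local system
$\mathcal X$ with stalk $X(m)$ and colimit $X(m+1)$. Set
$\Phi(\mathcal F)=\colim(\mathcal F\wedge\mathcal X)$ and $Y=\Phi(D_0)$. The
degree one map $R_0\to D_0$ gives the map $X(m)=\Phi(R_0)\to Y$.

Suppose that $w\colon W\to\Phi(R_0)$ is null in $Y$. By
Lemma~\ref{dividedpowers}, the map $R_0\to P_J$ of degree $p^{J-1}$ factors
through the degree one map to $D_0=P_1$. Therefore $p^{J-1}w$ is killed by
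the composite
\[ \Phi(R_0)\to\Phi(P_J\wedge R_J)\to\Phi(P_J) \]
induced by maps of degree one. The fiber of $R_J\to\one$ is
$(2mp^J-1)$-connective, so the second map is injective on $[W,-]$. By
Lemma~\ref{onestep}, multiplication by $p^J$ on $\Phi(R_0)$ factors through
the first map. Thus $p^{2J-1}w=0$.
\end{proof}

The second comparison is cruder, but its errors can be summed over $m$.

\begin{proposition}
\label{tail}
Let $W$ be a finite spectrum of dimension $\leq n$. The kernel of
$[W,X(m)]\to[W,X(m+1)]$ is zero unless $m+1$ is a power of $p$. In that case
it has $\exp_p\leq(n+1)/m$.
\end{proposition}
\begin{proof}
By Beardsley \cite[Cor.~13]{Bea17} and \cite[Lem.~4.4]{ACB}, $X(m+1)$ is the
free $\mathbb E_1$-$X(m)$-algebra on the pointed module $X(m)\to M$, where
$M$ is the cofiber of a class $\chi\in\pi_{2m-1}X(m)$. The free algebra on a
pointed module $M$ has a natural James filtration $F_k(M)$, with
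$F_0(M)=X(m)$ and $F_k/F_{k-1}$ the $k$th tensor power of $M/X(m)$ over
$X(m)$; see the proof of \cite[Prop.~1]{Bea19}.

Since $H_*X(m)=\Zp[b_1,\dots,b_{m-1}]\subset H_*MU$, the group
$\pi_{2m-1}X(m)$ is the cokernel of the Hurewicz map from $\pi_{2m}MU$ to the
indecomposables of $H_*MU$ in degree $2m$. By Milnor's calculation, this is
$\mathbb Z/p$ if $m+1$ is a power of $p$, and zero otherwise. In the latter
case $M$ retracts onto $X(m)$, and hence so does $X(m+1)$.

In the former case $p\chi=0$, so there is a map of pointed modules
$M\to M'$, where $M'$ is $X(m)$ pointed by $p$. Let
$k=\floor{(n+1)/2m}$. A map $w\colon W\to X(m)$ which is null in $X(m+1)$ is
null in $F_k(M)$ by connectivity, and so is null in $F_k(M')$. But
$F_k(M')/X(m)$ is built from the spectra $X(m)\wedge(S^0/p)^{\wedge j}$ for
$1\leq j\leq k$, each of which is annihilated by $p^2$. Hence $p^{2k}w=0$.
\end{proof}

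\begin{proof}[Proof of Theorems~\ref{detect} and~\ref{MUcase}]
Clearly $\gamma(\theta;MU)\leq\gamma(\theta;S^0)$. By
Proposition~\ref{layer},
\[ o_n(\theta^{\wedge s};X(m))\leq o_n(\theta^{\wedge s};Y)+O(\log n). \]
With Proposition~\ref{extension}, this gives
$\gamma(\theta;X(m))\leq\gamma(\theta;Y)\leq\gamma(\theta;X(m+1))$. Using
this below $m$ and Proposition~\ref{tail} from $m$ on, we find
\[
\gamma(\theta;S^0)\leq\gamma(\theta;X(m))\leq
\gamma(\theta;MU)+\sum_{p^l>m}\frac1{p^l-1}.
\]
Letting $m\to\infty$ proves Theorem~\ref{detect}. Since
$\theta_{MU}\wedge MU$ is null, it follows that $\gamma(\theta_{MU};S^0)=0$.
By Lemma~\ref{universal}, this is Theorem~\ref{MUcase}.
\end{proof}

We will use Theorem~\ref{MUcase} in the following form.

\begin{corollary}
\label{retractions}
Let $\epsilon>0$. There are an integer $t\geq 1$ and a nondecreasing sequence
of integers $0\leq b_j\leq\epsilon j+O(1)$ with the following property. Let
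$T_j$ be the cofiber of $(I_{MU}^{\wedge t})^{(j)}\to S^0$. Then there are
maps $\rho_j\colon T_j\to S^0$ with
\[
\rho_j|_{S^0}=p^{b_j},\qquad \rho_{2j}|_{T_j}=p^{b_{2j}-b_j}\rho_j .
\]
\end{corollary}
\begin{proof}
Choose $s$ and a nondecreasing sequence $c_j\leq\epsilon j/2+O(1)$ with
$e_{MU}(j,s)\leq c_j$. Let $K=I_{MU}^{\wedge s}$, and let $T'_j$ be the
cofiber of $K^{(j)}\to S^0$. By Lemma~\ref{universal}, $p^{c_j}$ extends to a
map $\sigma_j\colon T'_j\to S^0$. Take $t=2s$. The maps
\[
\kappa_j\colon(K\wedge K)^{(j)}\subset K^{(j)}\wedge K^{(j)}
\xrightarrow{\theta_{MU}^{\wedge s}\wedge1}K^{(j)}
\]
induce maps $\pi_j\colon T_j\to T'_j$ compatible in $j$, and
$p^{c_j}\kappa_j=0$. The difference
$\sigma_{2j}|_{T'_j}-p^{c_{2j}-c_j}\sigma_j$ factors through
$\Sigma K^{(j)}$. Its composite with $\pi_j$ thus factors through
$\Sigma\kappa_j$, and is annihilated by $p^{c_j}$. Now put
$\rho_j=p^{c_j}\sigma_j\pi_j$ and $b_j=2c_j$.
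\end{proof}

\section{Upper bounds}

From now on we fix $h$, and write $E=\BP h$ and $d=2p^{h+1}-2$.

We need to keep track of the classical Adams filtration of maps and of
nullhomotopies. For this we use Pstr\k{a}gowski's stable symmetric monoidal
$\infty$-category $\Syn$ of $p$-local $H\F$-synthetic spectra, with unit
$\sS$. We recall the following from \cite{Pst} and \cite[\S9 and App.~A]{BHS}.

\begin{enumerate}[(a)]
\item There is a symmetric monoidal functor $\nu$ from spectra to $\Syn$. It
preserves filtered colimits, and those cofiber sequences which are short exact
in mod $p$ homology. The spheres $\sS^{a,f}=\Sigma^{-f}\nu S^{a+f}$ are
compact invertible generators, and they define groups $\pi_{a,f}$. Here $a$ is
the stem and $f$ the filtration.
\item There are classes $\lambda\in\pi_{0,-1}\sS$ and
$\tilde p\in\pi_{0,1}\sS$ with $\lambda\tilde p=p$. Inverting $\lambda$ gives
an exact symmetric monoidal functor $|-|$ to spectra, with $|\nu X|=X$.
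\item The $\infty$-category of $\sS/\lambda$-modules is the stable
$\infty$-category of comodules over the dual Steenrod algebra, and
$\pi_{*,*}(\nu X/\lambda)$ is the Adams $E_2$-page of $X$.
\item Let $(-)^\wedge$ denote $\lambda$-completion. If $X$ is bounded below,
then $(\nu X)^\wedge=\nu(X^\wedge_p)$. If moreover $X$ is of finite type and
its $E_2$-page lies in even stems, then $\lambda$ acts injectively on
$\pi_{*,*}\nu X$, with cokernel the $E_2$-page.
\end{enumerate}
The last statement is usually given for $X^\wedge_p$. It follows for $X$,
because $\pi_{a,f}\nu(X^\wedge_p)$ is a subgroup of finite index in
$\pi_aX^\wedge_p$, and so surjects onto $\pi_a(X^\wedge_p/X)$.

\begin{definition}
The \emph{weight} of the bidegree $(a,f)$ is $a-df$. For $X\in\Syn$, we write
$X\geq c$ if $\pi_{*,*}X$ vanishes in weights $<c$. We call $X$
\emph{bounded} if this holds for some $c$.
\end{definition}

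Thus a bounded object has a vanishing line of slope $1/d$. Bounded objects
form a thick subcategory which is closed under shifts. Since $\lambda$ has
positive weight, $X/\lambda\geq c$ implies $X^\wedge\geq c$.

By (a), the fiber of $\sS\to\nu E$ is a map
$\tilde\theta\colon\Sigma^{0,1}\nu I_E\to\sS$ with
$|\tilde\theta|=\theta_E$. Let $\mathcal N\subset\Syn$ consist of those $X$
for which $\tilde\theta^{\otimes s}\otimes X$ is null for some $s$. This is a
thick tensor ideal. It is closed under $\lambda$-completion, since
$\tilde\theta^{\otimes s}\otimes X^\wedge$ factors through
$(\tilde\theta^{\otimes s}\otimes X)^\wedge$.

Let $\Lambda=\nu MU$, a commutative algebra. Then
\[ \pi_{*,*}(\Lambda/\lambda)=\F[q_0,q_1,\dots][x_i : i\geq1,\ i\neq p^l-1], \]
where $x_i$ has bidegree $(2i,0)$, and $q_j\in\pi_{2p^j-2,1}\Lambda$
satisfies $\lambda q_j=v_j$.

\begin{lemma}
\label{flat}
For $0\leq i\leq h$, every module over $R=\Lambda[q_i^{-1}]$ lies in
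$\mathcal N$.
\end{lemma}
\begin{proof}
Put $A=\pi_{*,*}R$ and $A'=\pi_{*,*}(R\otimes\nu E)$. We claim that
$A\to A'$ is injective with flat cokernel.

We have $H_*(E;\F)=\F[\bar\xi_1,\bar\xi_2,\dots]\otimes
\bigwedge(\bar\tau_j:j>h)$, with $Q_l\bar\tau_j=\bar\xi_{j-l}^{\,p^l}$ and
$\bar\xi_0=1$. At $p=2$ this holds additively, with $\bar\xi_j=\zeta_j^2$ and
$\bar\tau_j=\zeta_{j+1}$. By change of rings, the $E_2$-page of $MU\wedge E$
is the homology of the Koszul complex over $\F[q,x,\bar\xi]$ on the elements
\[ r_j=\sum_{l=0}^jq_l\,\bar\xi_{j-l}^{\,p^l}\qquad(j>h). \]
These form a regular sequence, since $r_j-q_j$ involves only $q_l$ with
$l<j$. So the $E_2$-page is even, $\lambda$ is a nonzerodivisor on $A$ and
$A'$, and
\[
A'/\lambda=\colim_N\ (A/\lambda)[\bar\xi_1,\dots,\bar\xi_N]/(r_{h+1},\dots,r_N).
\]
At a point of $\operatorname{Spec}A/\lambda$, let $l\leq h$ be least with
$q_l\neq0$. There $r_j$ is a unit times $\bar\xi_{j-l}^{\,p^l}$ plus a
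polynomial in the earlier variables. Hence each fiber of the $N$th algebra
above is nonempty of dimension $h$. That algebra is therefore a relative
complete intersection, and is faithfully flat. So $A/\lambda\to A'/\lambda$
is faithfully flat.

After inverting $\lambda$, the map $A\to A'$ is obtained from
$v_i^{-1}MU_*\to v_i^{-1}MU_*E$ by adjoining $\lambda^{\pm1}$. This is also
faithfully flat, because $\operatorname{Spec}E_*$ is faithfully flat over
the moduli stack of formal groups above the locus of height $\leq h$
\cite{Lan,Nau}.

It follows that $A\to A'$ is injective, that $\lambda$ is a nonzerodivisor on
the cokernel $N$, and that $N/\lambda$ and $N[\lambda^{-1}]$ are flat over
$A/\lambda$ and $A[\lambda^{-1}]$. Thus $\operatorname{Tor}^A_{>0}(N,-)$
vanishes on $\lambda$-power torsion modules and on $A[\lambda^{-1}]$-modules.
It then vanishes on all modules, which proves the claim.

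Let $F=R\otimes\Sigma^{0,1}\nu I_E$. Its homotopy is a shift of $N$. By the
claim and the K\"unneth formula, $\tilde\theta^{\otimes2}\otimes R$ is a
composite $F\otimes_RF\to F\to R$ of two maps which vanish on homotopy. The
homotopy of $F\otimes_RF$ is countably presented and flat, so it has
projective dimension $\leq1$. Hence $F\otimes_RF$ is the cofiber of a map of
projective $R$-modules, and the composite is null as a map of $R$-modules.
\end{proof}

To transfer this information from $\Lambda$ to the sphere, we use Palmieri's
theorem that a finite object over the Steenrod algebra has a self-map parallel
to its vanishing line. The cofiber has a vanishing line of smaller slope, and
the slopes that occur can accumulate only at zero. We stop as soon as the
slope is at most $1/d$, and obtain the following statement.

\begin{theorem}[Palmieri \cite{Pal92}, {\cite[Ch.~2]{Pal01}}; see also \cite{Kra}]
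\label{palmieri}
There are compact $\sS/\lambda$-modules $M_0=\sS/\lambda,M_1,\dots,M_r$ such
that $M_r$ is bounded, and each $M_i$ with $i\geq1$ is the cofiber of a
self-map $y_i$ of $M_{i-1}$ of negative weight.
\end{theorem}

Let $\Gamma\to\sS\to L$ be the cofiber sequence of the finite localization of
$\Syn$ away from $M_r$ \cite[\S3.3]{HPSt}. Thus $\Gamma$ lies in the
localizing subcategory generated by the shifts of $M_r$, and
$L\otimes M_r=0$.

\begin{proposition}
\label{localization}
\begin{enumerate}[(a)]
\item $\Gamma/\lambda$ is bounded.
\item For every $X\in\Syn$, the object $(L\otimes\Lambda\otimes X)^\wedge$
lies in $\mathcal N$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), we show by descending induction that each $\Gamma\otimes M_i$ is
bounded. We have $\Gamma\otimes M_r=M_r$. Since $M_r\otimes M_{i-1}$ is
bounded and $y_i$ has negative weight, $M_r\otimes M_{i-1}[y_i^{-1}]=0$.
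Hence $\Gamma\otimes M_{i-1}[y_i^{-1}]=0$. So for each nonzero class $z$ in
the homotopy of $\Gamma\otimes M_{i-1}$, there is a last nonzero multiple
$y_i^Nz$. This multiple comes from $\Gamma\otimes M_i$ by the boundary map,
so its weight has a lower bound independent of $z$. The weight of $z$ is at
least as large.

For (b), let $Q=\Lambda/(q_0,\dots,q_h)$. The homotopy of $Q/\lambda$ is
polynomial on generators of nonnegative weight, so $Q/\lambda$ is bounded.
The endomorphism algebra of the $\Lambda$-module $Q\otimes M_{i-1}$ lies in
the thick subcategory generated by shifts of $Q/\lambda$, and so is bounded
too. Therefore $y_i$ is nilpotent on $Q\otimes M_{i-1}$. If
$L\otimes Q\otimes M_i=0$, then $y_i$ is also invertible on
$L\otimes Q\otimes M_{i-1}$, which must then vanish. By descending induction,
$L\otimes Q/\lambda=0$.

Let $\Lambda'$ be the tensor product over $\Lambda$ of the fibers of
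$\Lambda\to\Lambda[q_i^{-1}]$ for $0\leq i\leq h$. It is built from shifts of
$Q$ by colimits and extensions, so $(L\otimes\Lambda'\otimes X)^\wedge=0$. The
cofiber $\Lambda/\Lambda'$ has a finite filtration by modules over the
$\Lambda[q_i^{-1}]$, so it lies in $\mathcal N$ by Lemma~\ref{flat}. Thus
$(L\otimes\Lambda\otimes X)^\wedge\simeq
(L\otimes(\Lambda/\Lambda')\otimes X)^\wedge$ lies in $\mathcal N$.
\end{proof}

We can now prove the upper bound of Theorem~\ref{main}.

\begin{proposition}
\label{upper}
There are $s_0$ and $C$ with $e_E(n,s)\leq n/d+C$ for all $n\geq 0$ and
$s\geq s_0$.
\end{proposition}
\begin{proof}
Apply Corollary~\ref{retractions} with $\epsilon=1/4d$, to get $t$, $T_j$,
$\rho_j$, and $b_j\leq j/4d+C_2$. The fiber of $\sS\to\Lambda$ is
$\Sigma^{0,1}\nu I_{MU}$. For $1\leq j\leq\infty$, let $\tilde T_j$ be the
cofiber of the resulting map
\[ \Sigma^{0,t}\nu\bigl((I_{MU}^{\wedge t})^{(j)}\bigr)\to\sS , \]
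so that $|\tilde T_j^\wedge|=(T_j)^\wedge_p$. Put
$G(X)=(\Gamma\otimes X)^\wedge$. This is an exact functor with a natural map
to $X^\wedge$.

Our cell structures are minimal, so $\nu$ preserves them. Hence, for $j<j'$,
the object $\tilde T_{j'}/\tilde T_j$ is built from spheres of weight
$\geq j-dt$, and $\tilde T_1$ is built from spheres of weight $\geq-dt$. By
Proposition~\ref{localization}(a), there is a constant $C_1\geq1$ with
\begin{equation}
\label{vanishing}
G(\tilde T_{j'}/\tilde T_j)\geq j-C_1\quad(j<j'\leq\infty),\qquad
G(\tilde T_1)\geq-C_1 .
\end{equation}

The object $\tilde T_\infty$ has a finite filtration with quotients of the
form $\Lambda\otimes X$. By Proposition~\ref{localization}(b), we may choose
$s_0$ such that $\tilde\theta^{\otimes s_0}\otimes(L\otimes\tilde
T_\infty)^\wedge$ is null. None of the choices so far depends on $n$.

Now fix $n$. Let $x\colon W\to S^0$ be the restriction of
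$\theta_E^{\wedge s_0}$ to the $n$-skeleton, and let $k$ be the least integer
with
\[ dk>n+C_1+dC_2+1 . \]
By Lemma~\ref{universal}, it is enough to show that $p^kx=0$. Since $W$ is
finite, we may check this in $[W,(S^0)^\wedge_p]$.

Put $\tilde W=\Sigma^{0,s_0}\nu W$, which is built from spheres of weight
$\leq n$. A map $z\colon\Sigma^{0,f}\tilde W\to G(\tilde T_j)$ induces a map
$|z|\colon W\to(T_j)^\wedge_p$. We will construct, for smaller and smaller
powers $j$ of two, maps
\begin{equation}
\label{invariant}
z_j\colon\Sigma^{0,k-b_j}\tilde W\to G(\tilde T_j)
\qquad\text{with}\qquad\rho_j\circ|z_j|=p^kx .
\end{equation}
The source of $z_j$ is built from spheres of weight at most
\begin{equation}
\label{weight}
n-dk+db_j<\frac j4-C_1-1 .
\end{equation}

To begin, let $j$ be the least power of two greater than $n+C_1$. Then
$j\leq2(n+C_1)$, and so $b_j\leq k$. By the choice of $s_0$, the composite
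$\tilde W\to\sS\to\tilde T_\infty^\wedge$ lifts to $G(\tilde T_\infty)$. By
\eqref{vanishing}, it lifts further to a map
$z\colon\tilde W\to G(\tilde T_j)$. The map
$(T_j)^\wedge_p\to(T_\infty)^\wedge_p$ is injective on $[W,-]$ by
connectivity, so $|z|$ is $x$ followed by the inclusion of $S^0$. Thus
$\rho_j|z|=p^{b_j}x$, and we take $z_j=\tilde p^{\,k-b_j}z$.

Suppose that $z_{2j}$ has been constructed. By \eqref{vanishing} and
\eqref{weight}, it is null in $G(\tilde T_{2j}/\tilde T_j)$, so it lifts to a
map $z'$ with target $G(\tilde T_j)$. Then
\[ p^kx=\rho_{2j}|z_{2j}|=p^{b_{2j}-b_j}\rho_j|z'| , \]
and $z_j=\tilde p^{\,b_{2j}-b_j}z'$ satisfies \eqref{invariant}.

Finally, $z_1$ is null by \eqref{vanishing} and \eqref{weight}. Hence
$p^kx=0$.
\end{proof}

\section{Lower bounds}

Our examples are $MU$-modules on which $v_1,\dots,v_h$ vanish and $p$ is a
nilpotent multiple of $v_{h+1}$. After smashing with $E$, the class $v_{h+1}$
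becomes in turn a multiple of $p$, and the two relations force $p=0$.

\begin{proposition}
\label{lower}
For each $k\geq0$ there is a connective spectrum $X$ of finite type such that
$p$ annihilates $E\wedge X$ and $\pi_{kd}X\simeq\mathbb Z/p^{k+1}$.
\end{proposition}
\begin{proof}
Write $v=v_{h+1}$. Let $R$ be the quotient of $MU$ by all the polynomial
generators other than $v$, so that $R_*=\Zp[v]$. Let
$V=\bigvee_{i=0}^kS^{id}$. Let $w\colon\Sigma^{-d}V\to V$ send each summand
to the one below it and the bottom summand to zero. Define $X$ by the cofiber
sequence
\[ R\wedge V\xrightarrow{\ p-vw\ }R\wedge V\longrightarrow X . \]
The first map is injective on homotopy, so $\pi_*X$ is
$\Zp[v,w]/(w^{k+1},p-vw)$ with generator in degree $kd$. In that degree we
get $\Zp[vw]/((vw)^{k+1},p-vw)=\mathbb Z/p^{k+1}$.

A nonzerodivisor $a\in MU_*$ acts by zero on the $MU$-module $MU/a$
\cite{Str}, hence on $MU/a\wedge_{MU}M$ for every $M$. Regard $E\wedge R$ as
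a module over $MU\wedge MU$. The class $v_{h+1}$ from the first factor acts
on it by zero, and so do $v_1,\dots,v_h$ from the second factor. The two
copies of $v_{h+1}$ agree modulo the invariant ideal $(p,v_1,\dots,v_h)$. It
follows that the second copy acts as $pu$ for some $u\in\pi_d(MU\wedge MU)$.

Thus $E\wedge X$ is the cofiber of $p(1-uw)$ on $E\wedge R\wedge V$. Since
$uw$ is nilpotent, $E\wedge X\simeq(E/p)\wedge R\wedge V$, and this is
annihilated by $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is Proposition~\ref{upper}. For the lower bound, take
$k=\floor{n/d}$ and suspend the spectrum $X$ above, so that
$\pi_nX=\mathbb Z/p^{k+1}$. Multiplication by $p$ on $X$ lifts to
$I_E\wedge X$, so $p^s$ lifts to $I_E^{\wedge s}\wedge X$. The subgroup
$p^s\pi_nX$ therefore has filtration $\geq s$. It has order $p^{k+1-s}$ if
$s\leq k+1$, and otherwise there is nothing to prove.
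\end{proof}

\begin{example}
\label{filtone}
For $h\geq1$ one cannot take $s_0=1$: we have
$e_E(n,1)\geq m=\floor{\frac{n+1}{2p-2}}$. Indeed, put $k=e_E(n,1)$. By
Lemma~\ref{universal}, $p^k\colon S^0\to S^0$ extends over the
$(n+1)$-skeleton of $E$. Let $M$ be the cofiber of $\alpha_1$, or of $\eta$
if $p=2$. The unit of $E$ extends over $M^{\wedge m}$, so we obtain a map
$M^{\wedge m}\to S^0$ of degree $p^k$ on the bottom cell. Its effect on
$BP$-homology is determined rationally, and sends the top cell
$t_1^{\otimes m}$ to $\pm p^k(v_1/p)^m$. Hence $k\geq m$.
\end{example}

\section{The Hurewicz map}

We now return to the comparison of homotopy with $E$-homology.

\begin{proof}[Proof of Theorem~\ref{postnikov}]
Part (b) follows from Proposition~\ref{lower} by suspension. For (a),
consider the $E$-module $\tau_{\leq n}(E\wedge X)$. Its homotopy is
annihilated by $p^c$, and $E_*$ has global dimension $h+1$. By the universal
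coefficient spectral sequence, the module itself is annihilated by $p^{c'}$,
where $c'=(h+2)c$. So $p^{c'}$ times the Hurewicz map $X\to E\wedge X$
factors through an $(n+1)$-connective spectrum.

Let $i\colon W\to X$ be an $n$-skeleton. It follows that, for any map
$W\to I_E^{\wedge j}\wedge X$, its multiple by $p^{c'}$ lifts to
$I_E^{\wedge(j+1)}\wedge X$. Hence $p^{s_0c'}i$ lifts to
$I_E^{\wedge s_0}\wedge X$, and by connectivity to
$(I_E^{\wedge s_0})^{(n)}\wedge X$. By Lemma~\ref{universal}, $p^Ni=0$ for
$N=s_0c'+e_E(n,s_0)$. Then $p^N\colon X\to X$ factors through the
$(n+1)$-connective spectrum $X/W$, so $p^N$ annihilates $\tau_{\leq n}X$.
Proposition~\ref{upper} gives the stated bound on $N$.
\end{proof}

There is also a bound for the cokernel of the Hurewicz map. A fixed number of
Adams differentials decides whether a class is spherical, up to the same power
of $p$.

\begin{corollary}
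Let $X$ be connective, and let $y\in E_nX$ be a cycle for the differentials
$d_1,\dots,d_{s_0}$ of the $E$-based Adams spectral sequence. Then $p^ky$ lies
in the image of $\pi_nX$ for some $k\leq n/d+C$.
\end{corollary}
\begin{proof}
The obstruction to lifting $y$ is its boundary in $\pi_{n-1}(I_E\wedge X)$.
By hypothesis this boundary has filtration $\geq s_0$ in the connective
spectrum $I_E\wedge X$. Apply Theorem~\ref{main}.
\end{proof}

\section{Applications}

We end with three consequences. First, the growth rate in Theorem~\ref{main}
depends only on the thick tensor ideal generated by $E$.

\begin{corollary}
\label{others}
Let $E'$ be a connective ring spectrum of finite type with $\pi_0E'=\Zp$,
which generates the same thick tensor ideal as $\BP h$. Then for each
sufficiently large $s$,
\[ e_{E'}(n,s)=\frac{n}{2p^{h+1}-2}+O(1). \]
This applies to $ku$ and $ko$ with $h=1$, and to $\mathit{tmf}$ at $p=2$ with
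$h=2$.
\end{corollary}
\begin{proof}
The spectra $Z$ for which some $\theta_{E'}^{\wedge a}\wedge Z$ is null form
a thick tensor ideal containing $E'$, and hence $E$. So a power of
$\theta_{E'}$ factors through $\theta_E$, and vice versa. For a suitable $a$
we get
\[ e_E(n,as)\leq e_{E'}(n,s),\qquad e_{E'}(n,as)\leq e_E(n,s), \]
and the formula follows from Theorem~\ref{main}.

The spectrum $ku$ is a finite wedge of shifts of $\BP1$, and
$ku\simeq ko\wedge C\eta$. At $p=2$, there is a finite even complex $DA(1)$
such that $\mathit{tmf}\wedge DA(1)$ is a form of $\BP2$ \cite{Mattmf}, and
hence is equivalent to $\BP 2$ \cite{Lee}. Both $C\eta$ and $DA(1)$ generate
the unit ideal, by the thick subcategory theorem \cite{HS}.
\end{proof}

Next, exponential torsion in a connective spectrum must already be visible on
a single line of its Adams--Novikov spectral sequence.

\begin{corollary}
\label{lines}
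Let $X$ be connective. Suppose that, for each fixed $s\geq0$, the torsion
subgroup of the Adams--Novikov group $E_2^{s,n+s}(X)$ has $\exp_p=o(n)$. Then
the torsion subgroup of $\pi_nX$ has $\exp_p=o(n)$.
\end{corollary}
\begin{proof}
Given $\epsilon>0$, choose $s$ as in Theorem~\ref{MUcase}. Multiplication by
$p^{o(n)}$ moves the torsion of $\pi_nX$ into filtration $\geq s$, where it is
annihilated by $p^{\epsilon n+O(1)}$.
\end{proof}

For $X=S^0$, each line has $\exp_p=O(\log n)$ by \cite[\S2]{Bur}. We thus
recover Burklund's theorem that $\exp_p(\pi_nS^0)=o(n)$, without using the
nilpotence theorem.

Finally, we let the filtration grow with the degree.

\begin{corollary}
\label{twovar}
As $n\to\infty$, uniformly in $s\geq s_0$,
\[ e_{\BP h}(n,s)=\max\left(\frac{n}{2p^{h+1}-2}-s,\ 0\right)+o(n). \]
\end{corollary}
\begin{proof}
The lower bound is part of Theorem~\ref{main}. By \cite[App.~B]{BHS}, there
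is a nondecreasing function $\delta(m)=o(m)$ such that $e_E(m,t)=0$ whenever
$t\geq m/d+\delta(m)$. If $s<s_0+\delta(n)$, the upper bound of
Theorem~\ref{main} suffices. Otherwise put
\[ m=\min\bigl(n,\ \floor{d(s-s_0-\delta(n))}\bigr),\qquad k=e_E(n-m,s_0). \]
By Lemma~\ref{universal}, $\theta_E^{\wedge(s-s_0)}$ factors through an
$(m+1)$-connective spectrum, and $p^k\theta_E^{\wedge s_0}$ factors through an
$(n-m+1)$-connective one. Their smash product is null on the $n$-skeleton.
Hence $e_E(n,s)\leq k\leq(n-m)/d+C$, as required.
\end{proof}

\begin{remark}
We do not know the least admissible value of $s_0$. Theorem~\ref{mathew} and
Example~\ref{filtone} are consistent with $s_0=h+1$.
\end{remark}

\end{document}
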